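\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\bG}{\mathbf G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

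\title{Universal Conductance Fluctuations for Block Band Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we prove the classical predictions of mesoscopic physics for the conductance of a disordered wire. The wire is a Gaussian band matrix with $L$ blocks of size $W$, attached to two leads, and its variance profile may vary from block to block. For $1\ll L\le W^{1-\epsilon}$, the conductance equals the value given by Ohm's law plus an asymptotically Gaussian variable. This variable has mean $-1/3$ and variance $2/15$ in the real case, and mean $0$ and variance $1/15$ in the complex case. The exponent $1$ in the range of $L$ is optimal. We also obtain Dorokhov's bimodal law for the transmission eigenvalues and a central limit theorem for their polynomial statistics. The proof builds the wire one block at a time and derives a system of inequalities for multi-resolvent traces at its two ends, with a gain of $L/W$ at each level.
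\end{abstract}

\section{Introduction}
\subsection{Background and History}

In 1985, Altshuler \cite{Alt} and Lee and Stone \cite{LS} predicted that the conductance $g$ of a phase-coherent disordered metal varies from sample to sample by about one conductance quantum, whatever the size of the sample and the strength of the disorder. For a wire that is much longer than the mean free path and much shorter than the localization length, the prediction is
\begin{equation}\label{eq:prediction}
\E g\approx g_0-\tfrac13\one_{\beta=1},\qquad \operatorname{Var} g\approx\frac{2}{15\beta}.
\end{equation}
Here $g_0$ is given by Ohm's law, and $\beta$ is $1$ for real Hamiltonians and $2$ for complex ones. The shift $-1/3$ is called weak localization, and the second formula is called universal conductance fluctuations. Dorokhov \cite{Dor} predicted that the transmission eigenvalues have the bimodal density $g_0/(2T\sqrt{1-T})$, which implies that the shot noise is one third of its Poisson value \cite{BB}.

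Physicists have derived these formulas in several ways. One way uses the Dorokhov--Mello--Pereyra--Kumar (DMPK) equation, a macroscopic model for the transfer matrix \cite{MS}. It also gives the variance of every linear statistic \cite{BR,CM}. Another applies supersymmetry to a chain of random matrices \cite{IWZ}, a version of Wegner's orbital model \cite{Weg}. A third is Nazarov's circuit theory \cite{Naz,CN}. We refer to \cite{Bee} for a survey.

Rigorous results that start from a Hamiltonian are scarce. The papers \cite{BD,BBD,VV} obtain equations of DMPK type from Anderson-type models on a strip, by sending the disorder to zero with the number of channels fixed. Bachmann, Butz and De Roeck \cite{BBD} also prove Ohm's law for the DMPK ensembles. Erd\H{o}s, Kr\"uger and Nemish \cite{EKN} determine the density of transmission eigenvalues of a quantum dot, which is a mean-field model.

Closed wires are now much better understood. Yau and Yin \cite{YY} proved delocalization and quantum diffusion for block band matrices with $L\le W^{1-\epsilon}$ blocks of size $W$, and Erd\H{o}s and Riabov \cite{ER} treated general profiles and entries. See \cite{Dro} for the localized regime and \cite{GR} for the crossover. These works concern the self-adjoint matrix without leads. To our knowledge, \eqref{eq:prediction} has not been proved for any Hamiltonian whose disorder is fixed and whose length and width grow together. We prove it for Gaussian block band matrices in the range $L\le W^{1-\epsilon}$.

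\subsection{Difficulties in the case of long wires}

The conductance is a trace of the form $\Tr(P_1GP_LG^*)$, where $G$ is the resolvent of the open wire and $P_x$ is the projection onto the $x$th block. For a fixed number of blocks, the fluctuations of resolvent traces are a question of second order free probability \cite{DMB}. When $L$ grows, expansions lose powers of $L$, because the variance profile $S$ satisfies $\|(1-S)^{-1}\|\asymp L^2$ and the spectral parameter is real inside the wire. Moreover, $g$ has size $W/L$, and we need to know it up to an additive error $o(1)$.

We close our estimates in the spirit of the scheme by which Adhikari, Dubova, Xu and Yin \cite{ADXY} proved eigenstate thermalization for generalized Wigner matrices. They split each term containing the variance profile into products of traces against diagonal matrices. This creates new observables, modified by the profile, so no single equation closes. One gets instead a system of inequalities for a growing family of observables. It is solved using a small prefactor at each level, a trivial bound at a high level, and a continuity argument.

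The argument of \cite{ADXY} uses a spectral gap of $S$, which we do not have. Our proof rests on two devices. First, as in the DMPK approach, we switch on the disorder one block at a time. The splitting then only produces observables at the two ends of the current wire, where absorption keeps the resolvent bounded. Second, we package the observables into one log-determinant with a matrix-valued spectral parameter and follow it along characteristics. This removes the linear terms from the evolution. If $\Lambda_k$ denotes the size of the centered traces with at most $k$ resolvents, the result is roughly
\begin{equation}\label{eq:system-intro}
\Lambda_k\prec 1+\frac LW\sum_{i+j=k+2}\Lambda_i\Lambda_j .
\end{equation}
Together with the trivial bound $\Lambda_k\le C_kW$, this gives $\Lambda_k\prec1$. The conductance is then a martingale up to a computable drift, and the constants in \eqref{eq:prediction} come from a determinant.

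The use of characteristics for resolvents is standard; see \cite{SW}. Hierarchies of traces for band matrices, with their deterministic approximations, are due to \cite{YY}. The twisted boundary condition in Section \ref{sec:clt} is Nazarov's \cite{Naz}, and determinants of the kind found there appear in the physical calculations \cite{CN}.

\subsection{Conventions and Notation}

All limits are taken as $W\to\infty$. An event holds with overwhelming probability if, for every $D$, its complement has probability at most $W^{-D}$ for large $W$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le W^\delta Y$ with overwhelming probability for every $\delta>0$.

The sites are $1,\dots,L$. Site $x$ carries a set $[x]$ of $W$ indices, and $P_x$ is the corresponding projection on $\C^{WL}$. A function $f$ of the site is identified with $\sum_xf_xP_x$. We write $\tr$ for the unnormalized trace in a bounded dimension and $\Tr$ for the unnormalized trace in a growing dimension. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\rm tr}$. The Pauli matrices are $\sigma_1,\sigma_2,\sigma_3$.

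All series in $\theta$ and $\theta'$ are formal, and we only use their coefficients up to a fixed order. The norm of a series is the largest norm of these coefficients, and limits are taken coefficient by coefficient. Constants $c,C$ may depend on this order and on the fixed parameters in Assumption \ref{asmp}, but not on $W$, $L$ or the time.

\section{Main Results}

We begin with the model. The number $\kappa_x$ below measures the coupling between the sites $x$ and $x+1$.

\begin{assumption}\label{asmp}
Fix $\beta\in\{1,2\}$, $E\in(-2,2)$ and $c_0,\epsilon>0$. The length $L$ and the numbers $\kappa_0,\dots,\kappa_L$ may depend on $W$, and they satisfy
\[
L\to\infty,\qquad L\le W^{1-\epsilon},\qquad c_0\le\kappa_x\le\tfrac12-c_0 .
\]
Let $S$ be the symmetric tridiagonal $L\times L$ matrix with $S_{x,x+1}=\kappa_x$ and $S_{xx}=1-\kappa_{x-1}-\kappa_x$. The matrix $H$ is centered Gaussian, real symmetric if $\beta=1$ and complex Hermitian if $\beta=2$, with
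\begin{equation}\label{eq:cov}
\E H_{ab}H_{cd}=\frac{S_{xy}}W\big(\delta_{ad}\delta_{bc}+\one_{\beta=1}\delta_{ac}\delta_{bd}\big),\qquad a\in[x],\ b\in[y].
\end{equation}
\end{assumption}

Put $\rho=\frac12\sqrt{4-E^2}$ and $m=-E/2+\ii\rho$, so that $m^2+Em+1=0$ and $|m|=1$. Each lead consists of $W$ half-lines with unit hopping. The two leads are attached to the sites $1$ and $L$ with amplitudes $\sqrt{\kappa_0}$ and $\sqrt{\kappa_L}$. The Green's function of a half-line at its endpoint is $m$. Hence the resolvent of the open wire and its transmission matrix \cite{FL} are
\begin{equation}
G=\big(H-E-m\kappa_0P_1-m\kappa_LP_L\big)^{-1},\qquad \mathbf t=2\rho\sqrt{\kappa_0\kappa_L}\,P_1GP_L .
\end{equation}
Let $\mathbf r=1+2\ii\rho\kappa_LP_LGP_L$. We view $\mathbf r$ and $\mathbf t$ as $W\times W$ matrices. The Ward identity $\im G=\rho\,G^*(\kappa_0P_1+\kappa_LP_L)G$ gives $\mathbf r^*\mathbf r+\mathbf t^*\mathbf t=1$. The eigenvalues $T_1,\dots,T_W\in[0,1]$ of $\mathbf t^*\mathbf t$ are the transmission eigenvalues. The Landauer conductance, and its value for classical resistors in series, are
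\begin{equation}
g=\sum_iT_i,\qquad g_0=\frac{(4-E^2)W}{R},\qquad R=\sum_{x=0}^L\frac1{\kappa_x}.
\end{equation}

\begin{theorem}\label{thm:main}
Under Assumption \ref{asmp}, the following hold.
\begin{enumerate}
\item[(i)] The variable $g-g_0$ converges, in distribution and with all moments, to a Gaussian variable with mean $-\frac13\one_{\beta=1}$ and variance $\frac2{15\beta}$.
\item[(ii)] For every continuous function $f$ on $[0,1]$, we have in probability
\[
\frac1{g_0}\sum_iT_if(T_i)\longrightarrow\int_0^1\frac{f(T)}{2\sqrt{1-T}}\,\dd T .
\]
In particular, the Fano factor $g^{-1}\sum_iT_i(1-T_i)$ tends to $1/3$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $L\ge cW$, then $g_0$ is bounded, and (i) fails because $g\ge0$. Thus the exponent in Assumption \ref{asmp} is optimal. We do not treat the lengths $L=W^{1-o(1)}$ with $L\ll W$, nor non-Gaussian entries.
\end{remark}

Both statements follow from a central limit theorem for all polynomial statistics. Define $X_k$ and $\ell$ by
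\begin{equation}\label{eq:Xk}
\sum_i\log\big(1+T_i\sinh^2\theta\big)=\sum_{k\ge1}X_k\theta^{2k},\qquad
\ell(\theta)=\log\frac{\sinh\theta}\theta=\frac{\theta^2}6-\frac{\theta^4}{180}+\cdots .
\end{equation}

\begin{theorem}\label{thm:clt}
Under Assumption \ref{asmp}, there are deterministic numbers $\overline X_k=O(g_0L^{2-2k})$, independent of $\beta$ and with $\overline X_1=g_0$, such that the following holds. Any finitely many of the variables $X_k-\overline X_k$ converge jointly, in distribution and with all moments, to jointly Gaussian variables $\chi_k$ with
\begin{align}
\sum_k\E\chi_k\,\theta^{2k}&=-\tfrac12\one_{\beta=1}\,\ell(2\theta),\label{eq:mean}\\
\sum_{k,l}\operatorname{Cov}(\chi_k,\chi_l)\,\theta^{2k}\theta'^{2l}&=\frac2\beta\big[2\ell(\theta)+2\ell(\theta')-\ell(\theta+\theta')-\ell(\theta-\theta')\big].\label{eq:covlimit}
\end{align}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
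Since $X_1=g$, part (i) follows from the coefficients of $\theta^2$ in \eqref{eq:mean} and of $\theta^2\theta'^2$ in \eqref{eq:covlimit}. Since $g_0\to\infty$, we also have $X_k/g_0\to\delta_{k1}$ in probability. Differentiating in $\theta$ and substituting $v=\sqrt{1-T}$ shows that
\[
\int_0^1\log(1+T\sinh^2\theta)\frac{\dd T}{2T\sqrt{1-T}}=\theta^2 .
\]
Now $X_k=\sum_iT_if_k(T_i)$, where $f_k$ is a polynomial of degree exactly $k-1$. So (ii) holds for all polynomials, and then for all continuous $f$.
\end{proof}

We study the $X_k$ through a family of shorter wires. For $0\le t\le L$, put
\[
(S_t)_{xy}=S_{xy}\min\{1,(t+1-\min(x,y))_+\},\qquad \gamma_t=\one-S_t\one .
\]
Let $H_t$ be the continuous Gaussian process with independent increments whose covariance is \eqref{eq:cov} with $S_t$ in place of $S$. Define
\[
G_t=(H_t-E-m\gamma_t)^{-1},\qquad G_t^+=G_t,\qquad G_t^-=G_t^*.
\]
Then $G_0=m$, and we may take $G_L=G$. Almost surely $G_t$ exists for all $t$. Indeed, a null vector must vanish wherever $\gamma_t>0$, hence at site $1$ and at all sites $y>t$. It then vanishes at the sites $2\le y\le t$, because the blocks joining $y-1$ to $y$ have reached their final values, which are invertible.

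We call $(x-1,x]$ the \emph{stage} $x$. During this stage only the blocks $(x,x)$, $(x,x+1)$ and $(x+1,x)$ change, and $\gamma_t(y)=0$ for $1<y<x$. The sites $y>x+1$ are \emph{isolated}, meaning that their rows in $S_t$ vanish. The \emph{boundary} is
\[
\cB_t=\{1,x,x+1\}\cap\{1,\dots,L\}.
\]
Statements about the site $x+1$ are to be omitted when $x=L$. By inspection, $\gamma_t(1),\gamma_t(x+1)\ge c$, and
\begin{equation}\label{eq:dichotomy}
\text{either}\quad\gamma_t(x)\ge c,\qquad\text{or}\quad 1<x<L\ \text{ and }\ (S_t)_{xx},(S_t)_{x,x+1}\ge c .
\end{equation}

\begin{definition}[Sources]
Let $r$ be fixed, let $\Pi_+,\Pi_-$ be complementary diagonal projections on $\C^r$, and put $M^\circ=m\Pi_++\overline m\Pi_-$. A source is a sequence $F=(F_y)_{1\le y\le L}$ of $r\times r$ matrices of power series without constant term. At time $t$ we associate with it
\[
Z_y=E+\gamma_t(y)M^\circ+F_y,\qquad \bG=\Big(H_t\otimes1-\sum_yP_y\otimes Z_y\Big)^{-1},
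\]
and the solution $M=(M_y)$, with constant term $M^\circ$, of the Dyson equation
\begin{equation}\label{eq:MDE}
-M_y^{-1}=Z_y+(S_tM)_y .
\end{equation}
The entries $\bG_{ab}$ are $r\times r$ matrices. The constant term of $\bG$ is $\bG^\circ=G_t^+\otimes\Pi_++G_t^-\otimes\Pi_-$.
\end{definition}

In terms of $Y=M-M^\circ$, equation \eqref{eq:MDE} reads
\begin{equation}\label{eq:recursion}
(M^\circ)^{-1}Y_y(M^\circ)^{-1}-(S_tY)_y=F_y+\sum_{p\ge2}\big(-(M^\circ)^{-1}Y_y\big)^p(M^\circ)^{-1}.
\end{equation}
On each matrix entry the left side acts as $\omega-S_t$. Here $\omega=1$ if the two indices carry opposite signs, and $\omega=m^{\pm2}$ otherwise. These operators are invertible by Lemma \ref{lem:green}(i). So $M$ exists and is unique, and iterating \eqref{eq:recursion} gives
\begin{equation}\label{eq:Mexp}
M_{y_0}=\sum_{p\ge0}\ \sum_{y_1,\dots,y_p}\ \sum_{\tau_0,\dots,\tau_p\in\{+,-\}}K_t(\mathbf y,\boldsymbol\tau)\,\Pi_{\tau_0}F_{y_1}\Pi_{\tau_1}\cdots F_{y_p}\Pi_{\tau_p},
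\end{equation}
with scalars $K_t(\mathbf y,\boldsymbol\tau)$ that do not depend on $r$, $\Pi_\pm$ or $F$.

\begin{definition}[Control parameters]
A centered loop of length $p+1$ is a quantity
\[
\cD_t(\mathbf y,\boldsymbol\tau)=\Tr\big(P_{y_0}G_t^{\tau_0}P_{y_1}G_t^{\tau_1}\cdots P_{y_p}G_t^{\tau_p}\big)-WK_t(\mathbf y,\boldsymbol\tau).
\]
Let $\Lambda_k(t)$ be the maximum of $|\cD_t(\mathbf y,\boldsymbol\tau)|$ over the loops of length at most $k$ with all sites in $\cB_t$. We set $\Lambda_k(0)=0$.
\end{definition}

A centered loop that visits an isolated site vanishes, since such a site decouples from both $\bG$ and \eqref{eq:MDE}, and $\bG=M$ there. The Neumann series for $\bG$ shows that
\begin{equation}\label{eq:Dexp}
D_{y_0}:=\sum_{a\in[y_0]}\bG_{aa}-WM_{y_0}=\sum_{p\ge0}\ \sum_{y_1,\dots,y_p}\ \sum_{\boldsymbol\tau}\cD_t(\mathbf y,\boldsymbol\tau)\,\Pi_{\tau_0}F_{y_1}\Pi_{\tau_1}\cdots F_{y_p}\Pi_{\tau_p}.
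\end{equation}
The main estimate of the paper is the following.

\begin{theorem}\label{thm:control}
Under Assumption \ref{asmp}, for every fixed $k$ we have $\sup_{0\le t\le L}\Lambda_k(t)\prec1$.
\end{theorem}

Its proof needs one a priori bound, which we establish in Section \ref{sec:norm}.

\begin{lemma}\label{lem:norm}
There is an event $\Omega$ of overwhelming probability on which $\|P_yG_tP_{y'}\|\le C$ for all $x$, all $t\in[x-1,x]$ and all sites $y,y'\in\{1,x,x+1\}$.
\end{lemma}

\section{Proof of Theorem \ref{thm:control}}

\subsection{Bounds on $(\omega-S_t)^{-1}$}

For $f\in\C^L$ let $(\nabla f)_y=f_{y+1}-f_y$ for $0\le y\le L$, where $f_0=f_{L+1}=0$. Then
\begin{equation}\label{eq:laplace}
1-S=\nabla^*\kappa\nabla .
\end{equation}
In particular, the $n$th smallest eigenvalue of $1-S$ is comparable to $n^2/L^2$.

\begin{lemma}\label{lem:green}
Let $t$ belong to stage $x$.
\begin{enumerate}
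\item[(i)] $\|S_t\|\le1-cL^{-2}$, and $(m^{\pm2}-S_t)^{-1}$ has norm at most $C$ on $\ell^1$ and on $\ell^\infty$.
\item[(ii)] $0\le(1-S_t)^{-1}_{yy'}\le C$ for all $y$ and all $y'\in\cB_t$.
\item[(iii)] $(1-S_t)^{-1}_{y1}\le C/x$ for $y\in\{x,x+1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The diagonal of $S_t$ is nonnegative and its off-diagonal row sums are at most $1-2c_0$. So its spectrum lies in $[-1+2c_0,1]$. Since $0\le S_t\le S$ entrywise, \eqref{eq:laplace} gives $\|S_t\|\le\|S\|\le1-cL^{-2}$. The points $m^{\pm2}$ have distance at least $c$ from $[-1+2c_0,1]$. As $S_t$ is tridiagonal, the Combes--Thomas estimate bounds the $(y,y')$ entry of $(m^{\pm2}-S_t)^{-1}$ by $Ce^{-c|y-y'|}$. This proves (i).

The matrix $(1-S_t)^{-1}$ has nonnegative entries and maps $\gamma_t+S_t\gamma_t$ to $\one+S_t\one\le2$. By \eqref{eq:dichotomy}, $\gamma_t+S_t\gamma_t\ge c$ on $\cB_t$. This proves (ii).

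For (iii) we may assume $x\ge2$. Let $v_y=(1-S_t)^{-1}_{y1}$. The equations $((1-S_t)v)_y=0$ for $1<y<x$ say that $I=\kappa_y(v_y-v_{y+1})$ is constant for $1\le y<x$. By (ii), $|I|\le C/x$. Summing the equations over $y\ge x$ gives $\sum_{y\ge x}\gamma_t(y)v_y=I$. This bounds $v_{x+1}$, and it bounds $v_x$ in the first case of \eqref{eq:dichotomy}. In the second case we use $v_{x+1}=(S_t)_{x,x+1}v_x$.
\end{proof}

\subsection{Bounds on $M$}

A direct use of \eqref{eq:recursion} would lose a power of $L$ at each order. We avoid this with a conservation law.

\begin{lemma}\label{lem:M}
If the source $F$ is bounded and supported in $\cB_t$, then
\[
\max_y\|M_y\|+\sum_{y=1}^{L-1}\|M_{y+1}-M_y\|\le C .
\]
\end{lemma}

\begin{proof}
Let $t$ belong to stage $x$. Call a sequence \emph{regular} if its supremum and its total variation are at most $C$. Sums and products of regular sequences are regular. Suppose that the coefficients of $M$ of order less than $k$ are regular, and let $v_y$ be a fixed matrix entry of the coefficient of $\theta^k$ in $M_y$. By \eqref{eq:recursion}, we have $(\omega-S_t)v=f$, where $f$ is regular. Both $f$ and $v$ vanish for $y>x+1$.

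Suppose first that $\omega\ne1$. We have
\begin{equation}\label{eq:massive}
(\omega-1)v=f-(\omega-S_t)^{-1}(1-S_t)f .
\end{equation}
Moreover, $((1-S_t)f)_y=\gamma_t(y)f_y+\sum_{y'}(S_t)_{yy'}(f_y-f_{y'})$ has bounded $\ell^1$ norm. So $v$ is regular by Lemma \ref{lem:green}(i).

Suppose now that $\omega=1$. For $1<y<x$, the Dyson equation is
\begin{equation}\label{eq:interior}
-M_y^{-1}=E+M_y+\kappa_y(M_{y+1}-M_y)+\kappa_{y-1}(M_{y-1}-M_y).
\end{equation}
Taking the commutator with $M_y$, we see that $\kappa_y[M_y,M_{y+1}-M_y]$ is constant for $1\le y<x$. Consider our entry of its coefficient of order $k$. It equals $\pm2\ii\rho\kappa_y(v_{y+1}-v_y)$ plus products of a lower order coefficient of $M_y$ with a lower order coefficient of $M_{y+1}-M_y$. These products have bounded $\ell^1$ norm. Hence $v=v'+v''$, where $v''$ is regular and vanishes for $y>x$, and $\kappa_y(v'_{y+1}-v'_y)$ is constant for $1\le y<x$.

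It follows that $(1-S_t)v'=f-(1-S_t)v''$ is bounded and supported in $\cB_t$. By Lemma \ref{lem:green}(ii), $v'$ is bounded. Its increments on $[1,x]$ all have the same argument, so it is regular. This completes the induction.
\end{proof}

\subsection{The equation for the log-determinant}

For a source $F$, define
\begin{equation}
\Psi_t(F)=-\Tr\log(1-\bG^\circ F)-W\varphi_t(F),\qquad
\varphi_t(F)=\sum_y\log\det M_y-\frac12\sum_{y,y'}(S_t)_{yy'}\tr M_yM_{y'},
\end{equation}
where the constant term of $\varphi_t$ is discarded. If we vary $F$, then \eqref{eq:MDE} gives $\delta F=M^{-1}(\delta M)M^{-1}-S_t\,\delta M$. Therefore
\begin{equation}\label{eq:variation}
\delta\varphi_t=\sum_y\tr(M_y\,\delta F_y),\qquad\delta\Psi_t=\sum_y\tr(D_y\,\delta F_y).
\end{equation}

\begin{lemma}\label{lem:cyclic}
Every centered loop of length $k$ with sites in $\cB_t$ is the coefficient of $\theta^k$ in $\Psi_t(F)$, for a bounded deterministic source $F$ supported in $\cB_t$. Moreover, $\Lambda_k(t)\le CW$ on $\Omega$.
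\end{lemma}

\begin{proof}
Take $r=k$, label the basis by $0,\dots,k-1$, and give the $i$th basis vector the sign $\tau_i$. With $e_{ij}$ the matrix units and $0\le u\le1$, let
\[
F=\theta\sum_{i=1}^{k-1}P_{y_i}\otimes e_{i-1,i}+u\,\theta\,P_{y_0}\otimes e_{k-1,0}.
\]
For $u=0$, both $F$ and $M-M^\circ$ are strictly upper triangular, so $\Psi_t(F)=0$. By \eqref{eq:variation} and \eqref{eq:Dexp},
\[
\partial_u\Psi_t(F)=\theta\,(D_{y_0})_{0,k-1}=\theta^k\cD_t(\mathbf y,\boldsymbol\tau)+\text{higher powers of }\theta .
\]
So $u=1$ gives the required source. For $u=0$ we also have $(M_{y_0})_{0,k-1}=\theta^{k-1}K_t(\mathbf y,\boldsymbol\tau)$. Thus $|K_t|\le C$ by Lemma \ref{lem:M}, and the last claim follows from Lemma \ref{lem:norm}.
\end{proof}

Fix $t$ and a bounded deterministic source $F$ supported in $\cB_t$, with solution $M$. For $0\le s\le t$, we modify the source by the part of the profile that is still missing:
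\begin{equation}
F(s)=F+(S_t-S_s)(M-M^\circ).
\end{equation}
Then the same $M$ solves the Dyson equation at time $s$ with source $F(s)$. In other words,
\begin{equation}\label{eq:Zs}
Z(s)=-M^{-1}-S_sM .
\end{equation}
By Lemma \ref{lem:M}, $F(s)$ is bounded. It is supported on $\cB_s$ and on the sites that are isolated at time $s$. Inside time integrals, $\bG$ and $D$ refer to the time $s$ and the source $F(s)$, and $\dot S=\partial_sS_s$.

\begin{lemma}\label{lem:ito}
Up to constant terms, $\Psi_t(F)=\cN+\cQ+\one_{\beta=1}\cR$, where
\begin{align*}
\cN&=-\int_0^t\sum_{a,b}\tr(\bG_{ab})\,\dd(H_s)_{ba},\qquad
\cQ=\frac1{2W}\int_0^t\sum_{y,y'}\dot S_{yy'}\tr(D_yD_{y'})\,\dd s,\\
\cR&=\frac1{2W}\int_0^t\sum_{y,y'}\dot S_{yy'}\sum_{a\in[y],\,b\in[y']}\tr(\bG_{ab}\bG_{ab})\,\dd s .
\end{align*}
\end{lemma}

\begin{proof}
At time $0$ all sites are isolated, so $\Psi_0(F(0))=0$. Up to its constant term, $-\Tr\log(1-\bG^\circ F(s))$ is $-\log\det(H_s-Z(s))$. Write $\Gamma_y=\sum_{a\in[y]}\bG_{aa}$. We apply It\^o's formula to each coefficient. Since $\dot Z=-\dot SM$, we get
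\[
-\dd\log\det(H_s-Z(s))=-\Tr(\bG\,\dd H)-\sum_{y,y'}\dot S_{yy'}\tr(\Gamma_yM_{y'})\,\dd s+\tfrac12\Tr(\bG\,\dd H\,\bG\,\dd H).
\]
The first pairing in \eqref{eq:cov} splits the last term into the products $\frac1{2W}\sum\dot S_{yy'}\tr(\Gamma_y\Gamma_{y'})\,\dd s$. The second pairing gives $\dd\cR$. Finally, $M$ does not depend on $s$, so $-W\dd\varphi_s(F(s))=\frac W2\sum\dot S_{yy'}\tr(M_yM_{y'})\,\dd s$. The three quadratic expressions add up to $\dd\cQ$, because $D_y=\Gamma_y-WM_y$.
\end{proof}

\subsection{Bounds on $\cQ$, $\cN$ and $\cR$}

We write $\cQ_k,\cN_k,\cR_k$ for the coefficients of $\theta^k$, and $\langle\cdot,\cdot\rangle$ for the quadratic covariation on $[0,t]$. Put $\Lambda_k^*=\sup_{s\le t}\Lambda_k(s)$. The next lemma is the precise form of \eqref{eq:system-intro}.

\begin{lemma}\label{lem:system}
On $\Omega$, for every fixed $k\ge1$,
\begin{equation}\label{eq:system}
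|\cQ_k|\le C\frac LW\sum_{\substack{i+j=k+2\\ i,j\ge1}}\Lambda_i^*\Lambda_j^*,\qquad
\langle\cN_k,\overline{\cN_k}\rangle+|\cR_k|\le C\log L+C\frac LW\Lambda_2^* .
\end{equation}
\end{lemma}

\begin{proof}
Let $s$ belong to stage $x$. Then $\dot S$ is bounded and supported on $\{x,x+1\}^2$. Throughout the proof, $y,y'\in\{x,x+1\}$. By \eqref{eq:Dexp}, the coefficient of $\theta^i$ in $D_y$ is at most $C\Lambda_{i+1}(s)$. This gives the bound on $\cQ_k$.

By Lemma \ref{lem:norm} and the Neumann series, the blocks of $\bG$ between sites of $\cB_s$ have bounded norm. So each stage contributes at most $C$ to $\langle\cN_k,\overline{\cN_k}\rangle+|\cR_k|$. We use this for the first and the last stage, and assume from now on that $1<x<t$. The idea is to compare $\bG$ with a conjugate of $\bG^\circ$, for which the two integrands do not depend on $\theta$.

Put $d_x=\|M_{x+1}-M_x\|+\|M_x-M_{x-1}\|$. By \eqref{eq:interior},
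\begin{equation}\label{eq:nearly}
(M_x-m)(M_x-\overline m)=M_x^2+EM_x+1=O(d_x).
\end{equation}
Since $m\ne\overline m$, we can block diagonalize $M_x$ order by order. That is, $M_x=U(A_+\oplus A_-)U^{-1}$, where $U,A_+,A_-$ are bounded series with constant terms $1,m,\overline m$. The series $A_+-\overline m$ and $A_--m$ have bounded inverses. So \eqref{eq:nearly} gives $M_x=Q+O(d_x)$, where $Q=UM^\circ U^{-1}$. Define
\[
\widetilde\bG=(H_s\otimes1-E-\gamma_s\otimes Q)^{-1}=(1\otimes U)\,\bG^\circ\,(1\otimes U^{-1}).
\]
Then $\tr\widetilde\bG_{ab}$ and $\tr(\widetilde\bG_{ab}\widetilde\bG_{ab})$ do not depend on $\theta$.

Let $\Delta_w=Z_w(s)-E-\gamma_s(w)Q$. It is bounded for $w=1$, and it vanishes for $1<w<x$. For $w\in\{x,x+1\}$ it is $O(d_x)$, by \eqref{eq:Zs} and the identity $-Q^{-1}=E+Q$. The resolvent identity reads
\[
P_y(\bG-\widetilde\bG)P_{y'}=\sum_{w\in\{1,x,x+1\}}P_y\bG P_w\,\Delta_w\,P_w\widetilde\bG P_{y'} .
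\]
The terms with $w\ne1$ have trace norm at most $CWd_x$. For $w=1$, note that every term in the Neumann series of $P_y\bG P_1$ contains a factor $P_{w'}G_s^\pm P_1$ with $w'\in\{x,x+1\}$. By \eqref{eq:recursion} and Lemma \ref{lem:green}(iii),
\[
\|P_{w'}G_s^\pm P_1\|_{\HS}^2\le W(1-S_s)^{-1}_{w'1}+\Lambda_2(s)\le\frac{CW}x+\Lambda_2(s).
\]
The same bound holds for the adjoint factors in $P_1\widetilde\bG P_{y'}$. We conclude that
\[
\frac1W\|P_y(\bG-\widetilde\bG)P_{y'}\|_{\rm tr}\le C\Big(d_x+\frac1x+\frac{\Lambda_2(s)}W\Big).
\]
The operator norm of this block is bounded, so the same estimate holds with $\|\cdot\|_{\HS}^2$ in place of $\|\cdot\|_{\rm tr}$.

As $k\ge1$, we may replace $\bG$ by $\bG-\widetilde\bG$ in $\cN_k$. By \eqref{eq:cov}, the Hilbert--Schmidt estimate then bounds the rate of growth of $\langle\cN_k,\overline{\cN_k}\rangle$. In $\cR_k$ we may subtract $\tr(\widetilde\bG_{ab}\widetilde\bG_{ab})$, and the trace norm estimate bounds the integrand because $|\sum_{a,b}A_{ab}B_{ab}|\le\|A\|_{\rm tr}\|B\|$. We sum over $x$ and use $\sum_xd_x\le C$ from Lemma \ref{lem:M}.
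\end{proof}

\subsection{Continuity argument for bounding $\Lambda_k$}

\begin{proof}[Proof of Theorem \ref{thm:control}]
Fix $0<\delta<\epsilon/3$ and let $k_0=\lceil1/\delta\rceil+1$. By Lemma \ref{lem:cyclic}, on $\Omega$ we have $\Lambda_{k_0+1}(t)\le W^{(k_0+1)\delta}$ for all $t$.

Choose a grid in $[0,L]$ that contains the integers and has mesh of order $W^{-C_1}$, with $C_1$ large. With overwhelming probability, $H_t$ varies by at most $W^{1-C_1/2}$ in norm on each cell. This variation and that of $\gamma_t$ are supported on the current boundary, so the resolvent identity and Lemma \ref{lem:norm} control the variation of the traces. By \eqref{eq:recursion} and Lemma \ref{lem:green}(i), each $K_t$ is Lipschitz with a constant that is polynomial in $L$. Thus, on each cell, every centered loop of length at most $k_0$ with sites in the current boundary varies by at most $1$.

For each grid point $t$ and each such loop, let $k$ be its length and take the source given by Lemma \ref{lem:cyclic}. The exponential inequality for continuous local martingales gives
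\[
\mathbb P\Big(|\cN_k|\ge W^{\delta/2},\ \langle\cN_k,\overline{\cN_k}\rangle\le(\log W)^2\Big)\le4\exp\big(-cW^\delta/(\log W)^2\big).
\]
There are polynomially many of these events. We work on the event of overwhelming probability on which none of them occurs, the variation bounds hold, and $\Omega$ holds.

We claim that $\Lambda_k(t)\le W^{k\delta}$ for all $k\le k_0$ and all grid points $t$. This is true at $t=0$. Suppose that it is true at the grid points before $t$. A loop through a site that enters the boundary at the start of a stage vanishes at that moment, since the site is isolated. So the variation bound gives $\Lambda_k^*\le2W^{k\delta}$ for all $k\le k_0+1$. By \eqref{eq:system}, the quadratic variations are at most $C\log L\le(\log W)^2$. Lemmas \ref{lem:cyclic}, \ref{lem:ito} and \ref{lem:system} now give
\[
\Lambda_k(t)\le W^{\delta/2}+C\log L+CW^{-\epsilon}W^{(k+2)\delta}\le W^{k\delta},\qquad k\le k_0 .
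\]
This proves the claim, and with it $\sup_t\Lambda_k(t)\le2W^{k\delta}$ for $k\le k_0$. Since $\delta$ can be taken arbitrarily small, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:clt}}\label{sec:clt}

In this section $t=L$, $r=2$ and $M^\circ=-E/2+\ii\rho\sigma_3$. The source is supported at the site $L$, where it equals
\begin{equation}\label{eq:twist}
F_L=\kappa_L\big(e^{\theta\sigma_1}M^\circ e^{-\theta\sigma_1}-M^\circ\big)=2\ii\rho\kappa_L\sinh\theta\;e^{\theta\sigma_1}\sigma_1\sigma_3 .
\end{equation}
We put $h=1/R$, which is comparable to $1/L$.

\subsection{The generating function and its leading term}

Let $\mathbf R=\mathbf r\oplus\mathbf r^*$. Then $2\ii\rho\kappa_L\sigma_3P_L\bG^\circ P_L=\mathbf R-1$. Since $\det e^{\theta\sigma_1}=1$, we find
\begin{align*}
\det(1-\bG^\circ F)&=\det\big(e^{-\theta\sigma_1}-\sinh\theta\,\sigma_1(\mathbf R-1)\big)=\det\big(\cosh\theta-\sinh\theta\,\sigma_1\mathbf R\big)\\
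&=\det\big(\cosh^2\theta-\sinh^2\theta\;\mathbf r^*\mathbf r\big)=\prod_i\big(1+T_i\sinh^2\theta\big).
\end{align*}
We define $\overline X_k$ as the coefficient of $\theta^{2k}$ in $-W\varphi_L(F)$. By Lemma \ref{lem:ito},
\begin{equation}\label{eq:decomp}
X_k-\overline X_k=-\cN_{2k}-\cQ_{2k}-\one_{\beta=1}\cR_{2k}.
\end{equation}

Set $M_0=M^\circ$ and $M_{L+1}=e^{\theta\sigma_1}M^\circ e^{-\theta\sigma_1}$. Then the Dyson equation is \eqref{eq:interior} for all $1\le y\le L$. Let $q_y=\frac12(\kappa_{y-1}^{-1}+\kappa_y^{-1})$.

\begin{lemma}\label{lem:solution}
The solution has the form
\[
M_y=e^{\phi_y\sigma_1}\widetilde M_ye^{-\phi_y\sigma_1},\qquad\widetilde M_y=\alpha_y+\ii\rho_y\sigma_3,
\]
where $\alpha_y,\rho_y$ are even series and $\phi_y$ is an odd series, all with real coefficients. Uniformly in $y$,
\begin{equation}\label{eq:solution}
v_y:=\phi_{y+1}-\phi_y=\frac{h\theta}{\kappa_y}+O(h^3),\qquad
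\widetilde M_y=M^\circ\Big(1-2h^2\theta^2q_y+h^2\theta^2\big((1-S)w\big)_y\Big)+O(h^4),
\end{equation}
where $w$ is a bounded sequence of diagonal matrices. Moreover, $\overline X_1=g_0$ and $\overline X_k=O(Wh^{2k-1})$.
\end{lemma}

\begin{proof}
By uniqueness, it suffices to construct a solution of this form with $\widetilde M_0=\widetilde M_{L+1}=M^\circ$, $\phi_0=0$ and $\phi_{L+1}=\theta$. We conjugate \eqref{eq:interior} by $e^{-\phi_y\sigma_1}$ and use
\[
e^{v\sigma_1}\sigma_3e^{-v\sigma_1}=\cosh2v\;\sigma_3+\sinh2v\;\sigma_1\sigma_3 .
\]
The off-diagonal part of the equation holds if, for some $J$ independent of $y$,
\begin{equation}\label{eq:current}
\kappa_y\rho_y\rho_{y+1}\sinh2v_y=2\rho^2J,\qquad0\le y\le L .
\end{equation}
The diagonal part is \eqref{eq:interior} for $\widetilde M$, with the following term added on the right:
\begin{equation}\label{eq:extra}
\ii\big[\kappa_y\rho_{y+1}(\cosh2v_y-1)+\kappa_{y-1}\rho_{y-1}(\cosh2v_{y-1}-1)\big]\sigma_3 .
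\end{equation}

We first treat $J$ as the formal variable and eliminate $v_y$ by \eqref{eq:current}. The diagonal equations can then be solved order by order in $J^2$. Each step only inverts $m^{\pm2}-S$, so all coefficients are bounded by Lemma \ref{lem:green}(i). The two diagonal entries of $\widetilde M_y$ are complex conjugates at each order. We get $v_y=J/\kappa_y+O(J^3)$, and \eqref{eq:extra} equals $4\ii\rho J^2q_y\sigma_3+O(J^4)$. So the coefficient of $J^2$ in the upper entry of $\widetilde M$ is
\[
4\ii\rho\,(m^{-2}-S)^{-1}q=-2m\big(q-(1-S)(m^{-2}-S)^{-1}q\big).
\]
Here we used \eqref{eq:massive} and $m^{-2}-1=-2\ii\rho/m$.

It remains to impose $\sum_{y=0}^Lv_y=\theta$. This says that $h\theta=J+O(J^3)$, where the right side is an odd series with bounded coefficients. Inverting it expresses $J=h\theta+\cdots$ as an odd series in $h\theta$ with bounded coefficients. This proves \eqref{eq:solution}. Finally, \eqref{eq:variation} and \eqref{eq:current} give
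\[
\partial_\theta\varphi_L(F)=\kappa_L\tr\big(M_L[\sigma_1,M_{L+1}]\big)=-4\kappa_L\rho_L\rho_{L+1}\sinh2v_L=-8\rho^2J .
\]
Integrating, we obtain $\overline X_1=4\rho^2Wh=g_0$ and the bound on $\overline X_k$.
\end{proof}

The form of the solution implies two symmetries, in which $\theta$ is treated as real:
\begin{equation}\label{eq:symmetries}
M_y^*=\sigma_2M_y\sigma_2,\qquad M_y(\theta)^{\mathsf T}=\sigma_3M_y(\theta)\sigma_3=M_y(-\theta).
\end{equation}
By \eqref{eq:Zs}, they also hold for $Z(s)$.

\subsection{The quadratic variation and the drift}

A prime denotes the same object with $\theta'$ in place of $\theta$. Let $\cC$ act on sequences $(A_y)_{1\le y\le L}$ of $2\times2$ matrices by $(\cC A)_y=M_yA_yM'_y$. If $\theta'=-\theta$, then by \eqref{eq:symmetries} this operator preserves the sequences of symmetric matrices and those of antisymmetric matrices. We write $\det_+$ and $\det_-$ for the determinants on these two subspaces.

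\begin{lemma}\label{lem:qv}
The coefficients of $\cN$ are real. Up to constant terms,
\begin{align}
\langle\cN,\cN'\rangle&=-\frac2\beta\log\det(1-\cC S)+O_\prec(L/W),\label{eq:qv}\\
\cR&=-\frac12\Big[\log{\det}_+(1-\cC S)-\log{\det}_-(1-\cC S)\Big]_{\theta'=-\theta}+O_\prec(L/W)\qquad\text{if }\beta=1.\label{eq:wl}
\end{align}
\end{lemma}

\begin{proof}
At time $s$, and for $y,y'\in\cB_s$, consider the linear map on $2\times2$ matrices
\[
\mathcal G_{yy'}:A\longmapsto\sum_{a\in[y],\,b\in[y']}\bG_{ab}\,A\,\bG'_{ba}.
\]
We apply \eqref{eq:Dexp} with $r=4$ to the source
\[
\begin{pmatrix}F(s)&\theta P_{y'}\otimes A\\0&F'(s)\end{pmatrix}.
\]
For this source, the upper right block of $\sum_{a\in[y]}\bG_{aa}$ is $\theta\,\mathcal G_{yy'}A$. The upper right block $\theta B$ of the solution of \eqref{eq:MDE} satisfies $B_w=M_w(\delta_{wy'}A+(S_sB)_w)M'_w$. Hence Theorem \ref{thm:control} gives, uniformly in $s$,
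\begin{equation}\label{eq:twopoint}
\mathcal G_{yy'}=W\,(\cC^{-1}-S_s)^{-1}_{yy'}+O_\prec(1).
\end{equation}

By \eqref{eq:symmetries}, the matrix $(\tr\bG_{ab})_{a,b}$ is Hermitian, and for $\beta=1$ it is also symmetric. So $\cN$ is real. The map $A\mapsto BAB'$ has trace $\tr B\tr B'$. Thus \eqref{eq:cov} and \eqref{eq:twopoint} give
\[
\langle\cN,\cN'\rangle=\frac2{\beta W}\int_0^L\sum_{y,y'}\dot S_{yy'}\tr\mathcal G_{yy'}\,\dd s
=\frac2\beta\int_0^L\Tr\big[\dot S(\cC^{-1}-S_s)^{-1}\big]\dd s+O_\prec(L/W).
\]
The last integrand is $-\partial_s\log\det(1-\cC S_s)$. This proves \eqref{eq:qv}.

Now let $\beta=1$ and $\theta'=-\theta$, so that $\bG'_{ba}=(\bG_{ab})^{\mathsf T}$. The map $A\mapsto BA^{\mathsf T}B'$ has trace $\tr(BB'^{\mathsf T})$. So the sum over $a,b$ in $\cR$ is the trace of $\mathcal G_{yy'}$ composed with transposition. Transposition commutes with $\cC$ and $S_s$, and it equals $\pm1$ on our two subspaces. The same integration proves \eqref{eq:wl}.
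\end{proof}

\subsection{The limit of the determinant}

\begin{lemma}\label{lem:det}
Up to constant terms,
\[
\log\det(1-\cC S)\longrightarrow\ell(\theta+\theta')+\ell(\theta-\theta').
\]
For $\theta'=-\theta$, in the same sense, $\log\det_+(1-\cC S)\to0$ and $\log\det_-(1-\cC S)\to\ell(2\theta)$.
\end{lemma}

\begin{proof}
We conjugate by the map $A_y\mapsto e^{\phi_y\sigma_1}A_ye^{-\phi'_y\sigma_1}$. This turns $\cC$ into $\widetilde\cC:A_y\mapsto\widetilde M_yA_y\widetilde M'_y$. It turns $S$ into an operator $\widetilde S$ with the same diagonal and with
\[
\widetilde S_{y,y+1}=\kappa_ye^{h\mathsf a/\kappa_y}+O(h^3),\qquad\widetilde S_{y+1,y}=\kappa_ye^{-h\mathsf a/\kappa_y}+O(h^3),\qquad\mathsf aA=\theta\sigma_1A-\theta'A\sigma_1 .
\]
By \eqref{eq:solution}, the nonconstant coefficients of $\log\det\widetilde\cC$ are $O(Lh^2)$. So it is enough to study $\cO=\widetilde\cC^{-1}-\widetilde S$.

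The constant term of $\cO$ is $\cO_0=\cC_0^{-1}-S$, where $\cC_0A=M^\circ AM^\circ$. On sequences of off-diagonal matrices it equals $1-S$. On the two diagonal entries it equals $m^{\mp2}-S$, which has a bounded inverse. Define $\cO_0^{-1/2}$ by the spectral theorem. By \eqref{eq:laplace},
\begin{equation}\label{eq:norms}
\|\nabla\cO_0^{-1/2}\|+\|\cO_0^{-1/2}\nabla^*\|\le C,\qquad\|\cO_0^{-1/2}\|_{\rm tr}\le CL\log L,\qquad\|\cO_0^{-1/2}\|_{\HS}^2\le CL^2 .
\end{equation}
Let $(\mathsf Df)_y=f_{y+1}-f_{y-1}$. We claim that
\begin{equation}\label{eq:Oexp}
\cO-\cO_0=-h\,\mathsf D\otimes\mathsf a+h^2q\otimes\big(2(\theta^2+\theta'^2)\cC_0^{-1}-\mathsf a^2\big)+h^2(\mathsf A\nabla+\nabla^*\mathsf B)+h^3\mathsf E,
\end{equation}
where $\mathsf A,\mathsf B,\mathsf E$ have bounded norm. This follows from \eqref{eq:solution} and two observations. First, the second order term of $\widetilde S$ is $h^2\mathsf V\otimes\mathsf a^2$, where
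\[
(\mathsf Vf)_y=\frac{f_{y+1}}{2\kappa_y}+\frac{f_{y-1}}{2\kappa_{y-1}}=q_yf_y+\frac{(\nabla f)_y}{2\kappa_y}-\frac{(\nabla f)_{y-1}}{2\kappa_{y-1}} .
\]
Second, multiplication by $(1-S)w=\nabla^*\kappa\nabla w$ has the form $\mathsf A\nabla+\nabla^*\mathsf B$, by summation by parts and the product rule.

Multiply \eqref{eq:Oexp} on both sides by $\cO_0^{-1/2}$, and call the result $\mathcal K$. We estimate the four terms with \eqref{eq:norms}. The map $\mathsf a$ exchanges diagonal and off-diagonal matrices, and $\mathsf D=-\mathsf D^*$ factors through $\nabla$. So the first term has trace zero and operator norm $O(h)$, and hence Hilbert--Schmidt norm $O(h^{1/2})$. The third and fourth terms have trace norm $O(h\log L)$. So does the restriction of the second term to diagonal matrices. What remains acts on off-diagonal matrices as
\[
\mathsf K\otimes\big(2\theta^2+2\theta'^2-\mathsf a^2\big),\qquad\mathsf K=h^2(1-S)^{-1/2}q\,(1-S)^{-1/2},
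\]
and it has bounded trace norm. Each coefficient of $\log\det(1+\mathcal K)=\sum_p(-1)^{p+1}\Tr\mathcal K^p/p$ is a finite sum. Therefore only this remaining operator contributes in the limit.

Since $\mathsf a^2A=(\theta^2+\theta'^2)A-2\theta\theta'\sigma_1A\sigma_1$, the second tensor factor has the eigenvalue $(\theta+\theta')^2$ on $\sigma_1$ and the eigenvalue $(\theta-\theta')^2$ on $\sigma_2$. To treat $\mathsf K$, let $\xi_y=h\sum_{0\le x<y}\kappa_x^{-1}$. Then
\[
h(1-S)^{-1}_{xy}=\xi_x(1-\xi_y)\quad(x\le y),\qquad hq_y=\tfrac12(\xi_{y+1}-\xi_{y-1}).
\]
So $\Tr\mathsf K^p$ is a Riemann sum for the trace of the $p$th power of the Dirichlet Green's operator on $[0,1]$. It converges to $\sum_{n\ge1}(\pi n)^{-2p}$, whatever the $\kappa_x$ are. The first claim now follows from $\ell(z)=\sum_{n\ge1}\log(1+z^2/(\pi n)^2)$.

If $\theta'=-\theta$, the conjugation and the operators $\cO$, $\cO_0$, $\mathsf a$ commute with transposition. The same estimates therefore apply on each of the two subspaces. As $\sigma_1$ is symmetric and $\sigma_2$ is antisymmetric, the two limits are $\ell(0)=0$ and $\ell(2\theta)$.
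\end{proof}

\subsection{Proof of Main Result}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
The claims about $\overline X_k$ are in Lemma \ref{lem:solution}. We examine the three terms in \eqref{eq:decomp}. By \eqref{eq:system} and Theorem \ref{thm:control}, $\cQ_{2k}\prec W^{-\epsilon}$. For $\beta=1$, Lemmas \ref{lem:qv} and \ref{lem:det} show that $\cR_{2k}$ converges to the coefficient of $\theta^{2k}$ in $\frac12\ell(2\theta)$. By the same lemmas, $\langle\cN_{2k},\cN_{2l}\rangle$ converges to the coefficient of $\theta^{2k}\theta'^{2l}$ in \eqref{eq:covlimit}. In each case the error is $o(1)$ with overwhelming probability.

Any real linear combination of the $\cN_{2k}$ is the final value of a continuous real local martingale. By the Dambis--Dubins--Schwarz theorem, it is a Brownian motion evaluated at its quadratic variation. This variation converges in probability to a constant, so the limit is Gaussian. This proves the joint convergence in distribution.

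On an event of overwhelming probability, the drifts and the quadratic variations are bounded. The exponential martingale inequality then gives uniform sub-Gaussian tails for $X_k-\overline X_k$ on that event. On its complement we use $|X_k-\overline X_k|\le CW$, which holds because $0\le T_i\le1$. So all moments are bounded, and hence they converge.
\end{proof}

\section{Proof of Lemma \ref{lem:norm}}\label{sec:norm}

\subsection{Reduction to one block}

Fix $t\in[x-1,x]$. The Ward identity $\im G_t=\rho G_t^*\gamma_tG_t=\rho G_t\gamma_tG_t^*$ gives
\[
\rho\,\gamma_t(y)\,\|P_yG_t^\pm P_{y'}\|^2\le\|P_{y'}G_tP_{y'}\| .
\]
Taking $y'=y$ bounds the diagonal blocks at the sites where $\gamma_t\ge c$. Once $P_xG_tP_x$ is also bounded, the same inequality bounds all the off-diagonal blocks. So it remains to bound $P_xG_tP_x$ in the second case of \eqref{eq:dichotomy}.

Let $V$ and $B$ be the blocks $(x,x)$ and $(x,x+1)$ of $H_t$. They are independent, and their entries have variances comparable to $1/W$. The event $\Omega_0=\{\|V\|,\|B\|\le C\}$ has probability at least $1-e^{-cW}$. The restriction of $H_t-E-m\gamma_t$ to the sites $1,\dots,x-1$ is almost surely invertible, by the argument used for $G_t$. The Schur complement formula gives
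\[
P_xG_tP_x=(V-\Sigma-\zeta BB^*)^{-1},\qquad\zeta=-\big(E+m\gamma_t(x+1)\big)^{-1}.
\]
Here $\im\zeta\ge c$ and $|\zeta|\le C$. The matrix $\Sigma$ is independent of $(V,B)$ and satisfies $\im\Sigma\ge0$. For $\beta=1$ it is symmetric, so that its Hermitian parts $\re\Sigma$ and $\im\Sigma$ are real.

\subsection{The net argument}

We first replace $\Sigma$ by a deterministic Hermitian matrix $A$, which is real if $\beta=1$. Put $\mathcal Y(A)=\|(V-A-\zeta BB^*)^{-1}\|$ and let $0<\eta\le1$. Suppose that $\Omega_0$ holds and that $\mathcal Y(A)\ge\eta^{-2}$. Then $\|(V-A-\zeta BB^*)v\|\le\eta^2$ for some unit vector $v$. Taking the imaginary part of the inner product with $v$ gives the first bound in
\begin{equation}\label{eq:smallvec}
\|B^*v\|\le C\eta,\qquad\|Vv-Av\|\le C\eta,
\end{equation}
and the second bound follows from the first. If $\beta=1$, we may take $v$ real by passing to its normalized real or imaginary part.

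The pair $(v,Av)$ belongs to the set $\{(v,Av):\|v\|=1,\ \|Av\|\le C\}$. This is a bounded subset of a space of real dimension $\beta W$. Whatever the norm of $A$, it therefore has an $\eta$-net with at most $(C/\eta)^{\beta W}$ points. One of these points satisfies \eqref{eq:smallvec} with a larger constant.

For a fixed unit vector $v$, the vector $B^*v$ and the component of $Vv$ orthogonal to $v$ are independent isotropic Gaussian vectors. Their real dimensions are $\beta W$ and $\beta(W-1)$, and their coordinates have variance at least $c/W$. So \eqref{eq:smallvec} has probability at most $(C\eta)^{\beta(2W-1)}$. A union bound over the net, followed by integration of the tail, gives
\begin{equation}\label{eq:momentY}
\mathbb P\big(\Omega_0,\ \mathcal Y(A)\ge\eta^{-2}\big)\le(C\eta)^{\beta(W-1)},\qquad\E\big[\one_{\Omega_0}\mathcal Y(A)^{W/4}\big]\le C^W,
\end{equation}
uniformly in $A$.

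\begin{proof}[Proof of Lemma \ref{lem:norm}]
Almost surely $B$ is invertible. Then the function
\[
z\longmapsto(V-\re\Sigma-z\im\Sigma-\zeta BB^*)^{-1}
\]
is bounded and analytic on the closed upper half-plane. Its value at $z=\ii$ is the Poisson integral of its boundary values. Hence
\[
\|P_xG_tP_x\|\le\int_{\mathbb R}\mathcal Y(\re\Sigma+z\im\Sigma)\,\frac{\dd z}{\pi(1+z^2)} .
\]
We condition on $\Sigma$ and use Jensen's inequality and \eqref{eq:momentY}. This gives $\E[\one_{\Omega_0}\|P_xG_tP_x\|^{W/4}]\le C^W$. By Markov's inequality, the bounds of the lemma hold at the fixed time $t$ with probability at least $1-Ce^{-cW}$.

Finally, take a union bound over all stages and over a grid of mesh $W^{-10}$. With overwhelming probability, $H_t-m\gamma_t$ varies by at most $W^{-1}$ on each cell, and the variation is supported on the sites $x$ and $x+1$. The Neumann series then involves only blocks that we have already bounded. It extends the bounds to all $t\in[x-1,x]$.
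\end{proof}

\end{document}
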